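\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}

\title{\large\bf Linear-size sparsifiers for the quantum cut Hamiltonian of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a weighted graph on $n$ vertices and let $\cH(G)$ be its quantum cut Hamiltonian, which is half the direct sum of the Laplacians of all token graphs of $G$. We show that the relative change in this $2^n\times2^n$ matrix under a change of weights is controlled by two conditions on $n\times n$ matrices. It follows that the quadratic form of $\cH(G)$ is preserved
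\begin{itemize}
\item within $1\pm\eps$ by some reweighted subgraph with $O(n/\eps^2)$ edges,
\item within $1\pm\eps$ by sampling $O(n\log n/\eps^2)$ edges according to effective resistance,
\item within $1\pm O(\sqrt\eps)$ by every graph that preserves the Laplacian of $G$ within $1\pm\eps$.
\end{itemize}
The first and third bounds are best possible up to constant factors.
\end{abstract}

\noindent{\em 2020 AMS Classification}: 05C50, 15A45, 68R10, 81P68

\bigskip

Throughout, $V=\{1,\ldots,n\}$. A \textit{weighting} $a$ assigns a real number $a_{ij}=a_{ji}$ to each pair of distinct vertices. A \textit{weighted graph} $G$ is a nonnegative weighting $w$, and its edges are the pairs of positive weight. A \textit{reweighted subgraph} of $G$ is a weighted graph whose edges are edges of $G$. With $e_1,\ldots,e_n$ the standard basis of $\R^n$, the \textit{Laplacian} of $a$ is
$$L(a)=\sum_{i<j}a_{ij}(e_i-e_j)(e_i-e_j)^T.$$
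The \textit{effective resistance} of an edge $e=ij$ of $G$ is $R_e=(e_i-e_j)^TL(G)^+(e_i-e_j)$, where $L(G)^+$ is the pseudoinverse. We write $A\preceq B$ when $B-A$ is positive semidefinite. The Euclidean and Frobenius norms are denoted by $\|\cdot\|$, the operator norm by $\|\cdot\|_{\rm op}$, and the all-one vector by $\one$.

Let $\tau_{ij}$ be the operator on functions $f:\{0,1\}^V\to\R$ that exchanges coordinates $i$ and $j$. Then $P_{ij}=\frac12(I-\tau_{ij})$ is an orthogonal projection, and the \textit{quantum cut Hamiltonian} of $a$ is
$$\cH(a)=\sum_{i<j}a_{ij}P_{ij}.$$
The largest eigenvalue of $\cH(G)$ is the Quantum Max Cut value of $G$. The $k$th \textit{token graph} (or \textit{Kikuchi graph}) $G^{(k)}$ has the $k$-subsets of $V$ as vertices, and two of them are joined with weight $w_{ij}$ when their symmetric difference is $\{i,j\}$. Identifying subsets with their indicator vectors gives
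$$2\cH(G)=L(G^{(0)})\oplus L(G^{(1)})\oplus\cdots\oplus L(G^{(n)}),\qquad G^{(1)}=G.$$
A weighted graph $G'$ on $V$ is a \textit{spectral $\eps$-approximation} of $G$ if $\pm(L(G')-L(G))\preceq\eps L(G)$. It is a \textit{quantum $\eps$-approximation} of $G$ if $\pm(\cH(G')-\cH(G))\preceq\eps\cH(G)$, that is, if it gives a spectral $\eps$-approximation of all the token graphs at once.

For a vector $z$ and an $n\times n$ matrix $\omega$, put $\cE(z)=z^*L(G)z$ and $\cE(\omega)=\tr(\omega^TL(G)\omega)$. Given $\theta>0$, call a weighting $a$ \textit{$\theta$-small} for $G$ if, for every $z\in\R^n$ and every real skew-symmetric $\omega$,
\begin{align}
\Big|\sum_{i<j}a_{ij}(z_i-z_j)^2\Big|&\le\theta\,\cE(z),\label{A1}\\
\Big|\sum_{i<j}a_{ij}(z_i-z_j)\,\omega_{ij}\Big|&\le\theta\sqrt{\cE(z)\,\cE(\omega)}.\label{A2}
\end{align}

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following hold for every weighted graph $G$ of order $n\ge2$ with at least one edge, and every $0<\eps\le1$.
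\begin{enumerate}[\rm(i)]
\item If $a$ is $\theta$-small for $G$, then $\pm\cH(a)\preceq C\theta\,\cH(G)$.
\item Some reweighted subgraph of $G$ with at most $Cn/\eps^2$ edges is a quantum $\eps$-approximation of $G$. It can be found deterministically in polynomial time.
\item Let $p$ be a probability distribution on the edges with $p_e\ge w_eR_e/(2n)$. Draw $N\ge Cn\ln n/\eps^2$ edges independently from $p$, and let each draw of $e$ contribute $w_e/(Np_e)$ to its new weight. With probability at least $1-1/n$, the result is a quantum $\eps$-approximation of $G$.
\item Every spectral $\eps$-approximation of $G$ is a quantum $C\sqrt\eps$-approximation of $G$. For a suitable $G$ of order $4$, this fails if $C$ is replaced by any number less than $\frac12$.
\end{enumerate}
\end{thm}

\begin{rem}
Spectral approximation was introduced in \cite{st}. For $L(G)$ alone, item (iii) is due to Spielman and Srivastava \cite{ss} and item (ii) to Batson, Spielman and Srivastava \cite{bss}. The latter paper also shows that large complete graphs require $\Omega(n/\eps^2)$ edges, so (ii) is optimal. Sparsification of Hamiltonians was studied in \cite{az,bbp}. To our knowledge, the best earlier result for $\cH(G)$ is that of Basu, Brakensiek, Kothari and Putterman \cite{bbkp}, who obtained $n/\eps^2$ edges up to logarithmic factors. This left open whether quantum cut sparsifiers of linear size exist, and item (ii) settles that question. Their proof combines expander decomposition with a comparison inequality of Alon and Kozma \cite{ak}, which rests on the octopus inequality of \cite{clr}. See \cite{hs,alon} for further comparisons of this kind.

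Our starting point is Afshari's proof \cite{af} that $nL(G)\succeq L(G^2)$ for a simple graph $G$ and its second power $G^2$. It begins with the identity
$$d_k\sum_{i\sim k}(x_i-x_k)^2-\sum_{\{i,j\}:\ i,j\sim k}(x_i-x_j)^2=\Big(\sum_{i\sim k}(x_k-x_i)\Big)^2$$
at a vertex $k$ of degree $d_k$, and sums it over $k$. We do the same with the operators $P_{ij}$ and with weights of both signs, in (\ref{star}) and (\ref{square}) below. The weights are read off from the square root of the matrix to be bounded, so that passing to the second power returns that matrix. The relation (\ref{anti}) behind this step is standard in work on Quantum Max Cut \cite{tak,watts}. The estimate of the error term follows the known comparison of Wigner--Yanase information with quantum Fisher information \cite{luo}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
We will prove (i) with the constant $C_0=10610$. Write $L=L(G)$.

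\medskip
(i)$\Rightarrow$(ii):
For an edge $e=ij$ with $i<j$, let
$$\alpha_e=(L^+)^{1/2}(e_i-e_j),\qquad u_e=\sqrt{w_e}\,\big(\alpha_e,\ \alpha_ee_j^T\big)\in\R^n\oplus\R^{n\times n}.$$
We regard $u_e$ as a vector of length $n+n^2$, and put $U=\sum_eu_eu_e^T$. The matrix $\sum_ew_e\alpha_e\alpha_e^T$ is the projection onto the range of $L$. Hence
$$\tr U=2\sum_ew_eR_e\le2n.$$
Also, for $x\in\R^n$ and $X\in\R^{n\times n}$,
$$\sum_e\langle u_e,(x,X)\rangle^2\le2\sum_ew_e(\alpha_e^Tx)^2+2\sum_{j=1}^n\sum_ew_e(\alpha_e^TXe_j)^2\le2\|x\|^2+2\|X\|^2,$$
so $U\preceq2I$.

Let $\theta=\eps/C_0$, and suppose that some numbers $s_e\ge0$ satisfy
\begin{equation}\label{op}
\Big\|\sum_es_eu_eu_e^T-U\Big\|_{\rm op}\le\theta.
\end{equation}
For $e=ij$, the vector $e_i-e_j$ lies in the range of $L$. As a skew-symmetric $\omega$ has zero diagonal, we get
$$\langle u_e,(L^{1/2}z,0)\rangle=\sqrt{w_e}\,(z_i-z_j),\qquad\langle u_e,(0,L^{1/2}\omega)\rangle=\sqrt{w_e}\,\omega_{ij}.$$
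The two test vectors have squared norms $\cE(z)$ and $\cE(\omega)$. Thus (\ref{op}) gives both (\ref{A1}) and (\ref{A2}) for the weighting $a_e=(s_e-1)w_e$. By (i), the graph with weights $s_ew_e$ is a quantum $\eps$-approximation of $G$.

It remains to find sparse $s_e$. We use the extension of \cite{bss} due to Cohen, Nelson and Woodruff \cite{cnw}: if vectors $v_e$, in any dimension, satisfy $\|\sum v_ev_e^T\|_{\rm op}\le1$ and $\sum\|v_e\|^2\le n$, then for $0<\delta<1$ a deterministic polynomial-time algorithm finds $s_e\ge0$, only $O(n/\delta^2)$ of them nonzero, with $\|\sum(s_e-1)v_ev_e^T\|_{\rm op}\le\delta$. Taking $v_e=u_e/\sqrt2$ and $\delta=\theta/2$ gives (\ref{op}).

\medskip
(i)$\Rightarrow$(iii):
It is enough to verify (\ref{op}) for the sampled weights. The matrix Bernstein inequality \cite{tropp} states that independent, mean-zero, symmetric $D\times D$ random matrices $Z_t$ with $\|Z_t\|_{\rm op}\le b$ and $\|\sum_t\mathbb EZ_t^2\|_{\rm op}\le v$ satisfy
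$$\Pr\Big(\Big\|\sum_tZ_t\Big\|_{\rm op}\ge\theta\Big)\le2D\exp\Big(-\frac{\theta^2}{2v+2b\theta/3}\Big).$$
If the $t$th draw is $e$, let $X_t=u_eu_e^T/p_e$ and $Z_t=(X_t-U)/N$. Then $\mathbb EX_t=U$ and $0\preceq X_t\preceq4nI$, so $\mathbb EX_t^2\preceq8nI$. We may therefore take $b=4n/N$, $v=8n/N$ and $D=n+n^2$. The probability that (\ref{op}) fails is at most $4n^2\exp(-N\theta^2/(19n))$. This is at most $1/n$ when $N\ge95\,n\ln n/\theta^2$.

\medskip
(i)$\Rightarrow$(iv):
Let $G'$ be a spectral $\eps$-approximation of $G$, with weights $w'$, and let $a=w'-w$. Then (\ref{A1}) holds with $\eps$ in place of $\theta$, for complex vectors as well as real ones. We show that (\ref{A2}) holds with $\theta=4\sqrt\eps$, so that $a$ is $4\sqrt\eps$-small.

Fix $z\in\R^n$. For $\phi\in\mathbb C^n$, put $m_{jk}=\frac12(|\phi_j|^2+|\phi_k|^2)$ and
$$J(\phi)=\sum_{j<k}a_{jk}(z_j-z_k)\operatorname{Im}(\phi_j\overline{\phi_k}),\qquad\beta(\phi)=\sum_{j<k}(2w_{jk}+|a_{jk}|)(z_j-z_k)^2m_{jk}.$$
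For $t>0$, let $\psi_j=\exp(\ii tz_j)\phi_j$. Since $|\exp(\ii x)-1-\ii x|\le x^2/2$ and $|\exp(\ii x)-1|\le|x|$ for real $x$, we have
$$\Big||\psi_j-\psi_k|^2-|\phi_j-\phi_k|^2-2t(z_j-z_k)\operatorname{Im}(\phi_j\overline{\phi_k})\Big|\le t^2(z_j-z_k)^2m_{jk}$$
and
$$|\psi_j-\psi_k|^2\le2|\phi_j-\phi_k|^2+2t^2(z_j-z_k)^2m_{jk}.$$
Sum the first inequality against $a_{jk}$, apply (\ref{A1}) to $\psi$ and $\phi$, and bound $\cE(\psi)$ by the second inequality. This yields
$$2t|J(\phi)|\le\eps\cE(\psi)+\eps\cE(\phi)+t^2\sum_{j<k}|a_{jk}|(z_j-z_k)^2m_{jk}\le3\eps\cE(\phi)+t^2\beta(\phi).$$
As $t>0$ is arbitrary, $|J(\phi)|\le\sqrt{3\eps\,\cE(\phi)\beta(\phi)}$.

Now let $\omega$ be real and skew-symmetric. The matrix $\ii\omega$ is Hermitian, so $\ii\omega=\sum_r\sigma_r\phi^r(\phi^r)^*$ for real $\sigma_r$ and an orthonormal basis $\phi^1,\ldots,\phi^n$ of $\mathbb C^n$. Thus
$$\omega_{jk}=\sum_r\sigma_r\operatorname{Im}(\phi^r_j\overline{\phi^r_k}),\qquad\sum_r\sigma_r^2\cE(\phi^r)=\cE(\omega).$$
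Since $\sum_r|\phi^r_j|^2=1$ for each $j$, $|a|\le w+w'$ and $L(G')\preceq2L$, we also have $\sum_r\beta(\phi^r)\le5\cE(z)$. By the Cauchy--Schwarz inequality,
$$\Big|\sum_{j<k}a_{jk}(z_j-z_k)\omega_{jk}\Big|=\Big|\sum_r\sigma_rJ(\phi^r)\Big|\le\sqrt{15\eps\,\cE(z)\cE(\omega)},$$
as required.

For the example, let $w_{12}=w_{34}=1$ and give the other four pairs weight $\eps$. Let $w'=w+a$, where $a_{13}=a_{24}=\eps$, $a_{14}=a_{23}=-\eps$ and $a_{12}=a_{34}=0$. Then
$$|z^TL(a)z|=2\eps|z_1-z_2||z_3-z_4|\le\eps\cE(z),$$
so $w'$ is a spectral $\eps$-approximation of $w$. Let $f$ equal $1+\sqrt\eps$ on $\{1,4\}$ and $\{2,3\}$, equal $1-\sqrt\eps$ on $\{1,3\}$ and $\{2,4\}$, and vanish on all other subsets. The value of $f^TP_{ij}f$ is $4\eps$ for $ij=12,34$, it is $(1+\sqrt\eps)^2$ for $ij=13,24$, and it is $(1-\sqrt\eps)^2$ for $ij=14,23$. Hence
$$f^T\cH(a)f=8\eps^{3/2},\qquad f^T\cH(G)f=12\eps+4\eps^2\le16\eps,$$
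and the ratio is at least $\sqrt\eps/2$.

\medskip
(i):
Since $-a$ is also $\theta$-small, it suffices to prove $\cH(a)\succeq-C_0\theta\,\cH(G)$. Let $y=2\theta w+a$ and $Y=L(y)$. By (\ref{A1}),
\begin{equation}\label{Y}
Y\succeq\theta L\succeq0.
\end{equation}
Let $M$ be the positive semidefinite square root of $Y$, and note that $M\one=0$. Define a nonnegative weighting $c$ by $c_{ij}=2M_{ij}^2$. We will show, in this order, that
$$\cH(y)\succeq-\cH(c),\qquad L(c)\preceq12\theta L,\qquad\cH(c)\preceq10608\,\theta\,\cH(G).$$

Let $i,j,k$ be distinct. Two of any three binary coordinates are equal, so the signed sum of the six permutations of these coordinates is zero:
$$I-\tau_{ki}-\tau_{kj}-\tau_{ij}+\tau_{ki}\tau_{kj}+\tau_{kj}\tau_{ki}=0.$$
In terms of the projections, this reads
\begin{equation}\label{anti}
2(P_{ki}P_{kj}+P_{kj}P_{ki})=P_{ki}+P_{kj}-P_{ij}.
\end{equation}
Fix $k$ and a vector $\xi\in\R^n$ orthogonal to $\one$. Using (\ref{anti}) and $\sum_{j\ne i,k}\xi_j=-\xi_i-\xi_k$, we find
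\begin{align}
2\Big(\sum_{i\ne k}\xi_iP_{ki}\Big)^2
&=2\sum_{i\ne k}\xi_i^2P_{ki}+\sum_{\{i,j\}\not\ni k}\xi_i\xi_j(P_{ki}+P_{kj}-P_{ij})\notag\\
&=\sum_{i\ne k}\xi_i^2P_{ki}-\sum_{i<j}\xi_i\xi_jP_{ij},\label{star}
\end{align}
where the last sum runs over all pairs of vertices. Take $\xi$ to be the $k$th column of $M$, and add over $k$. Since $\sum_kM_{ik}M_{jk}=Y_{ij}=-y_{ij}$ for $i\ne j$, the result is
\begin{equation}\label{square}
\cH(c)+\cH(y)=2\sum_{k=1}^n\Big(\sum_{i\ne k}M_{ik}P_{ki}\Big)^2\succeq0.
\end{equation}

Next we bound $L(c)$. Fix $z\in\R^n$, and let $Z=\operatorname{diag}(z_1,\ldots,z_n)$ and $K=ZM-MZ$. The matrix $K$ is skew-symmetric with entries $(z_i-z_j)M_{ij}$, so
$$z^TL(c)z=\|K\|^2.$$
Choose a real orthonormal eigenbasis of $M$, with eigenvalues $\mu_r\ge0$, and mark entries in this basis by a tilde. Then $\tilde K_{rs}=(\mu_s-\mu_r)\tilde Z_{rs}$. Define $\omega$ by $\tilde\omega_{rs}=\tilde K_{rs}/(\mu_r+\mu_s)$, with $\tilde\omega_{rs}=0$ if $\mu_r=\mu_s=0$. It is skew-symmetric and satisfies $M\omega+\omega M=K$. By (\ref{Y}),
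\begin{equation}\label{om}
2\theta\,\cE(\omega)\le2\tr(\omega^TY\omega)=\sum_{r,s}(\mu_r^2+\mu_s^2)\tilde\omega_{rs}^2\le\|K\|^2.
\end{equation}
On the other hand, $MK+KM=ZY-YZ$, and therefore
\begin{equation}\label{K}
\|K\|^2=\langle K,M\omega+\omega M\rangle=\langle ZY-YZ,\omega\rangle=-2\sum_{i<j}y_{ij}(z_i-z_j)\omega_{ij}.
\end{equation}
Keeping only the terms with $k\in\{i,j\}$ shows that
$$\cE(\omega)=\sum_{k}\sum_{i<j}w_{ij}(\omega_{ik}-\omega_{jk})^2\ge2\sum_{i<j}w_{ij}\omega_{ij}^2.$$
So $|\sum_{i<j}w_{ij}(z_i-z_j)\omega_{ij}|\le\sqrt{\cE(z)\cE(\omega)/2}$ by the Cauchy--Schwarz inequality. Together with (\ref{A2}), (\ref{om}) and (\ref{K}), this gives
$$\|K\|^2\le2(1+\sqrt2)\,\theta\sqrt{\cE(z)\cE(\omega)}\le(1+\sqrt2)\sqrt{2\theta\,\cE(z)}\;\|K\|.$$
As $2(1+\sqrt2)^2<12$, we conclude that
\begin{equation}\label{Lc}
L(c)\preceq12\theta L.
\end{equation}

It remains to pass from $L(c)$ to $\cH(c)$. Here the weights are nonnegative and a constant factor may be lost. Fix $f:\{0,1\}^V\to\R$, and let $\ell_{ij}=\|f-\tau_{ij}f\|$ and $\ell_{ii}=0$, so that $f^TP_{ij}f=\ell_{ij}^2/4$. We construct points $g_1,\ldots,g_n$ in a Euclidean space such that
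\begin{equation}\label{emb}
\tfrac1{17}\,\ell_{ij}^2\le\|g_i-g_j\|^2\le52\,\ell_{ij}^2.
\end{equation}
For distinct $i,j,k$ we have $\tau_{ij}=\tau_{jk}\tau_{ik}\tau_{jk}$, and each factor is an isometry. Hence
\begin{equation}\label{tri}
\ell_{ij}\le\ell_{ik}+2\ell_{jk},
\end{equation}
which also holds trivially when two indices coincide.

Let $\rho_i=\min_{j\ne i}\ell_{ij}$, and take a minimum spanning tree of the complete graph on $V$ with lengths $\ell_{ij}$. Each $i$ has a neighbor $\nu(i)$ in the tree with $\ell_{i\nu(i)}=\rho_i$. Otherwise we could add an edge of length $\rho_i$ at $i$ and delete the other edge at $i$ of the resulting cycle, obtaining a shorter tree. Let $V=A\cup B$ be the bipartition of the tree. Put $i'=i$ for $i\in A$ and $i'=\nu(i)$ for $i\in B$. Thus $i'\in A$ and $\ell_{ii'}\le\rho_i$.

For $i\in A$, arrange the values of $f$ in a matrix $N_i(f)$. Its rows are indexed by the coordinates in $A\setminus\{i\}$. Its columns are indexed by the pairs $(s,x)\in\{0,1\}\times\{0,1\}^B$, where $s$ is the value of coordinate $i$. Write $|X|=(X^TX)^{1/2}$ for a matrix $X$, and let $F_i=|N_i(f)|$. For distinct $i,j\in A$, the matrix $N_j(\tau_{ij}f)$ is $N_i(f)$ with its rows reordered, so $F_i=|N_j(\tau_{ij}f)|$. The Araki--Yamagami inequality \cite{ay} states that $\big\||X|-|X'|\big\|\le\sqrt2\,\|X-X'\|$ for matrices of the same size. It gives
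\begin{equation}\label{up}
\|F_i-F_j\|\le\sqrt2\,\ell_{ij}\qquad(i,j\in A).
\end{equation}
For $k\in B$, let $\Pi_k$ be the permutation matrix on the column indices that exchanges $s$ and $x_k$. Then $N_i(\tau_{ik}f)=N_i(f)\Pi_k$, and so $\ell_{ik}=\|N_i(f)(I-\Pi_k)\|=\|F_i(I-\Pi_k)\|$. Since $\Pi_k$ does not depend on $i$,
\begin{equation}\label{down}
\ell_{ik}\le\ell_{jk}+2\|F_i-F_j\|\qquad(i,j\in A,\ k\in B).
\end{equation}

Now let $g_i=(F_{i'},\rho_ie_i)$. For $i\ne j$,
$$\|g_i-g_j\|^2=\|F_{i'}-F_{j'}\|^2+\rho_i^2+\rho_j^2.$$
We have $\rho_i,\rho_j\le\ell_{ij}$, and so $\ell_{i'j'}\le5\ell_{ij}$ by (\ref{tri}). The upper bound in (\ref{emb}) follows from (\ref{up}). For the lower bound, let $k$ be the member of $\{j,\nu(j)\}$ that lies in $B$. The other member is $j'$, so $\ell_{j'k}=\rho_j$ and $\ell_{jk}\le\rho_j$. By (\ref{tri}), (\ref{down}) and the Cauchy--Schwarz inequality,
$$\ell_{ij}\le\ell_{i'k}+2\rho_i+2\rho_j\le2\|F_{i'}-F_{j'}\|+2\rho_i+3\rho_j\le\sqrt{17}\,\|g_i-g_j\|.$$
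This proves (\ref{emb}).

Applying (\ref{Lc}) to each coordinate of the $g_i$, we obtain
$$\sum_{i<j}c_{ij}\ell_{ij}^2\le17\sum_{i<j}c_{ij}\|g_i-g_j\|^2\le204\,\theta\sum_{i<j}w_{ij}\|g_i-g_j\|^2\le10608\,\theta\sum_{i<j}w_{ij}\ell_{ij}^2.$$
Since $f$ was arbitrary, $\cH(c)\preceq10608\,\theta\,\cH(G)$. Finally, by (\ref{square}),
$$\cH(a)=\cH(y)-2\theta\,\cH(G)\succeq-\cH(c)-2\theta\,\cH(G)\succeq-C_0\theta\,\cH(G).\qedhere$$
\end{proof}

\begin{rem}
Suppose that $\{0,1\}$ is replaced by an alphabet $\{1,\ldots,q\}$. Then (i) holds with the constant $qC_0$, and so $O(q^2n/\eps^2)$ edges suffice in (ii). The only step in the proof of (i) that needs $q=2$ is (\ref{star}), and it can be replaced as follows. Let $E_j^{rs}$ be the matrix units acting on coordinate $j$, so that $\tau_{ij}=\sum_{r,s}E_i^{rs}E_j^{sr}$. With $k$ and $\xi$ as in (\ref{star}), put
$$X^{rs}=\sum_{j\ne k}\xi_jE_j^{rs},\qquad W_{rst}=X^{tr}E_k^{1s}-X^{ts}E_k^{1r}.$$
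Expanding the products gives
\begin{align*}
\frac12\sum_{r,s,t}W_{rst}^TW_{rst}
&=\sum_{r,t}X^{rt}X^{tr}-\sum_{r,s,t}X^{rt}X^{ts}E_k^{sr}\\
&=2q\sum_{j\ne k}\xi_j^2P_{kj}+\sum_{\substack{i,j\ne k\\ i\ne j}}\xi_i\xi_j(\tau_{ij}-\tau_{ki}\tau_{kj}).
\end{align*}
Adding $(\xi_kI+\sum_{j\ne k}\xi_j\tau_{kj})^2$ cancels the products $\tau_{ki}\tau_{kj}$ and leaves
$$2q\sum_{j\ne k}\xi_j^2P_{kj}-4\sum_{i<j}\xi_i\xi_jP_{ij}\succeq0.$$
Thus $\cH(y)\succeq-\frac q2\cH(c)$, and the rest of the proof is unchanged. We do not know whether the dependence on $q$ can be removed.
\end{rem}

\end{document}
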